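\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\logstar}{\log^*\!}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\sgn}{sgn}

\title{Space-Efficient Integer Sorting:\\
The Iterated Logarithm Is Necessary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The time needed to sort $n$ integers below $n^c$, for fixed $c>1$, from
read-only memory with $O(S)$ bits of working memory is determined up to a
constant factor for all $S\ge\log n$. It is $\Theta(n^2/S+n\lambda)$, where
$\lambda$ is the least $k\ge1$ with $\log^{(k)}\!n\le\ceil{S/n}$. The upper
bound is attained by a deterministic word-RAM algorithm. The lower bound holds
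for randomized branching programs that may produce their output in any order.
In particular, sorting with $O(n)$ bits takes $\Theta(n\logstar n)$ time. Thus
Beame's trade-off $TS=\Omega(n^2)$ is not tight at linear space, and the
additive term $n\logstar n$ in the algorithm of Pagh and Pagter cannot be
removed. For output in ascending order a sharper statement is proved: For all
fixed $k\ge1$ and $\epsilon>0$, $kn$ accesses to the input suffice with
$O(n\log^{(k)}\!n)$ bits, while $(k+1-\epsilon)n$ accesses do not suffice with
asymptotically fewer bits. It is also shown that for $S\ge n$, deciding whether
the input has an even number of inversions takes $\Theta(n\lambda)$ time. The
proofs turn the hierarchy of stripes in Hagerup's space-efficient depth-first
search into a method for proving lower bounds.
\end{abstract}

\section{Introduction and Related Work}
\label{sec:intro}

Sorting is the classical test case for trade-offs between time and space. The
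input is a read-only array of $n$ \emph{keys}, the output goes to a write-only
medium, and an algorithm is charged for its running time $T$ and for the number
$S$ of bits in its working memory. We call an access to a key a \emph{probe}.
An algorithm that cannot store all keys must probe some of them repeatedly, and
the question is how often.

Two conventions for the output are in use. With \emph{sequential output}, the
keys are written in ascending order. With \emph{indexed output}, each of the
$n$ pairs consisting of a rank and the key of that rank is written once, in an
order chosen by the algorithm. Algorithms are stronger if they observe the
first convention, and lower bounds are stronger if they allow the second. In
what follows, logarithms are to base~2, $\log^{(k)}$ is the $k$th iterate of
$\log$, and $\logstar n$ is the least $k\ge1$ with $\log^{(k)}\!n\le1$.

Early results concerned algorithms that read the input in passes~\cite{MunP80}
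or only compare keys~\cite{BorFKLT81}. Borodin and Cook~\cite{BorC82} were the
first to deal with unrestricted algorithms. For keys of polynomial size and
indexed output they proved $TS=\Omega(n^2/\log n)$, to which Reisch and
Schnitger~\cite{ReiS82} added a factor of $\log\log n$. Beame~\cite{Bea91}
obtained $TS=\Omega(n^2)$ for sequential output. We know of no later
improvement. Recent extensions to cumulative memory~\cite{BeaK23}, quantum
algorithms~\cite{BeaHK26} and catalytic space~\cite{MorSW26} take the bounds of
Borodin and Cook and of Beame as their starting points. None of the lower bounds
just cited excludes sorting in $O(n)$ time with $O(n)$ bits.

On the side of algorithms, Pagter and Rauhe~\cite{PagR98}, improving a result
of Frederickson~\cite{Fre87}, showed how to sort deterministically in
$O(n^2/S)$ time with $O(S)$ bits whenever $\log n\le S\le n/\log n$. Their
algorithm is based on comparisons and therefore cannot go below
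$\Theta(n\log n)$ time. Pagh and Pagter~\cite{PagP02} considered integer keys
of $w\le n^{1-\Omega(1)}$ bits. They proved that if sorting is possible in time
$T'$, then it is possible, with high probability, in time
$T=O(T'+n\logstar n)$ with $O(n^2/T+w)$ bits. They also gave a deterministic
version that relies on a priority queue. For keys of polynomial size, radix
sorting yields $T'=O(n)$, so that Beame's bound is matched for all
$T\ge n\logstar n$. This left open whether the term $n\logstar n$ is needed,
and in particular whether one can sort in linear time with a linear number of
bits. The restriction to read-only input is essential here. If the input may be
overwritten, linear time is possible with a constant number of extra
words~\cite{FraMP07}.

Lower bounds are harder to come by for problems with a single bit of output.
Superlinear time bounds for unrestricted algorithms of limited space are due to
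Beame, Jayram and Saks~\cite{BeaJS01}, Ajtai~\cite{Ajt02} and Beame, Saks, Sun
and Vee~\cite{BeaSSV03}. Their bounds for problems related to sorting, such as
element distinctness, are superlinear only for $S=o(n)$. The same is true of
the bound $ST^2=\Omega(n^3)$ of Chakrabarti and Chen~\cite{ChaC17} for the
\emph{memory game}. In that problem every key occurs exactly twice, and the
$n/2$ pairs of positions with equal keys are to be output in any order.

Our point of departure is a result on a different problem.
Hagerup~\cite{Hag18} showed that a graph with $n$ vertices and $m$ edges can be
searched depth-first in $O(n+m\logstar n)$ time with $O(n)$ bits, or in linear
time with $O(n\log^{(k)}\!n)$ bits for every fixed~$k$. His algorithm cuts the
stack of the search into \emph{stripes}, and a vertex that has been dropped
from the stack remembers only its stripe. Stripes far from the top are long, so
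that few bits suffice to name them. As the top of the stack approaches a stripe,
the stripe is split into exponentially shorter ones. The approximate position of
a vertex therefore takes a constant number of bits on average, and it passes
through $O(\logstar n)$ levels of precision.

\section{New Results and Techniques}
\label{sec:results}

We show that sorting not only admits a hierarchy of this kind, but forces every
algorithm to pay for each of its levels. The number of levels is
\[
\lambda(n,S)=\min\{k\ge1\mid\log^{(k)}\!n\le\ceil{S/n}\}.
\]
It equals $\logstar n$ for $S\le n$ and $1$ for $S\ge n\log n$. By the following
lemma, constant factors in $S$ change it only by additive constants.

\begin{lemma}
\label{lem:lambda}
Let $s=\ceil{S/n}$ and let $t\ge0$ be an integer.
\begin{itemize}
\item[(a)] If $1\le k\le\lambda(n,S)-1-t$, then $\log^{(k)}\!n>2^ts$.
\item[(b)] If $\ceil{S'/n}\le2^ts$, then $\lambda(n,S')\ge\lambda(n,S)-t$.
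\end{itemize}
\end{lemma}

\begin{proof}
By definition, $\log^{(k)}\!n>s$ for $1\le k<\lambda(n,S)$. Since $2^z\ge2z$ for
all integers $z\ge1$, each logarithm that is removed at least doubles this lower
bound. This proves~(a), and (b) is a direct consequence.
\end{proof}

Our main result (Theorem~\ref{thm:main}) is that for every fixed $c>1$ and all
$S\ge\log n$, sorting $n$ keys below $n^c$ with $O(S)$ bits takes
\[
\Theta\bigl(n^2/S+n\,\lambda(n,S)\bigr)
\]
time, with or without randomization and under either output convention. Hence
the product $TS=\Theta(n^2)$ can be achieved exactly if $S=O(n/\logstar n)$,
and linear time can be achieved exactly if $S=\Omega(n\log^{(k)}\!n)$ for some
fixed~$k$. For indexed output, the theorem also removes the nearly logarithmic
gap left by~\cite{BorC82,ReiS82} at small values of~$S$.

For sequential output and $S\ge n$ we determine the number of probes up to an
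additive term of $O(n)$; it is $(\lambda(n,S)\pm O(1))n$. With a constant number
of probes per key, the space requirement falls in steps
(Corollary~\ref{cor:stairs}). It is $\Theta(n\log^{(k)}\!n)$ bits for every
budget between $kn$ and $(k+1-\epsilon)n$ probes.

The lower bound $\Omega(n\lambda(n,S))$ is not caused by the size of the output.
It already holds for deciding whether the number of \emph{inversions}, i.e., of
pairs $i<j$ for which the $i$th key exceeds the $j$th, is even. For $S\ge n$ it
is matched by an algorithm, so that we obtain a decision problem with a tight
superlinear time bound in a general model of computation. The same bounds hold
for the memory game.

The algorithm lets the sorted sequence take the place of Hagerup's stack. The
position of a key in that sequence is known with a precision that increases as
the output approaches it, and every increase costs one probe. A hierarchy with
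$\logstar n$ levels is also behind the earlier algorithm of Pagh and Pagter, and
for $S\le n$ our upper bound adds to theirs only that it is deterministic. Its
purpose is to cover $S>n$ and to use exactly the number of probes that the lower
bound calls for.

The main new idea is to impose the stripes on an arbitrary algorithm from the
outside. Cut the sorted sequence into $p$ stripes and consider the period in
which one of them is output. Even if all $sn$ bits of the memory are devoted to
this stripe at the beginning of the period, they amount to only $sp$ bits for
each of its keys. Now cut the sequence into $2^{\Theta(sp)}$ stripes, with a
large constant in the exponent. The memory cannot tell for many keys to which of
the finer stripes they belong. The first probe of a key within the period of its
coarse stripe therefore almost always comes before the period of its fine
stripe, and the key must be probed again. Different levels account for different
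probes, so their contributions add up.

At a single level we use the union bound over memory states of Borodin and
Cook, together with an estimate similar to the bound of Chakrabarti and Chen on
the number of matches found by few probes. Summing over a tree of time intervals
is familiar from the cell-probe bounds of P\v atra\c scu and
Demaine~\cite{PatD06}. Li, Liang, Yu and Zhou~\cite{LiLYZ23} used a tree whose
degrees grow like a tower to prove a trade-off with iterated logarithms for
dynamic dictionaries. For the decision problem we combine the hierarchy with a
decomposition into rectangles in the style of~\cite{BorRS93,BeaJS01}, and with
the known fact that the comparison of two integers has small
discrepancy~\cite{BraW16,SriY23}.

The lower bounds carry over to all larger keys, whereas our algorithm depends
on radix sorting. We make no claim about universes of size $n^{1+o(1)}$, and for
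the decision problem and the memory game we claim tightness only for $S\ge n$.

\section{Preliminaries}
\label{sec:prelim}

Throughout, $c>1$ is a constant, $u=\floor{n^c}$, and the input consists of keys
$x_1,\ldots,x_n\in\{0,\ldots,u-1\}$. Hidden constants may depend on $c$, and $n$
is assumed to exceed a suitable constant. Ranks are counted from~0. We put
\[
\gamma=\min\{c-1,1\}\qquad\mbox{and}\qquad R=\floor{n^\gamma},
\]
so that $R\le n$ and $nR\le u$.

Our algorithms run on a word RAM with words of $\Theta(\log n)$ bits, one key
per word, and constant-time arithmetic, shifts and bitwise Boolean operations.
Radix sorting to a base of $\Theta(n^{1/4})$ sorts $N\ge n^{1/4}$ integers of
$O(\log n)$ bits in $O(N)$ time with $O(N)$ words. We also need the encoding of
Elias~\cite{Eli74} and Fano.

\begin{lemma}
\label{lem:elias}
If $F$ is a power of $2$, a nondecreasing sequence of $N$ integers from
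$\{0,\ldots,NF-1\}$, each of $O(\log n)$ bits, can be stored in $N(2+\log F)$
bits and encoded and decoded in $O(N)$ time.
\end{lemma}

\begin{proof}
Store the $\log F$ least significant bits of each integer explicitly. The
remaining parts are nondecreasing and smaller than $N$, so their successive
differences can be written in unary with $2N$ bits.
\end{proof}

Lower bounds are proved for \emph{branching programs}~\cite{BorC82}. Such a
program is a directed acyclic graph with one source. Every node other than a
sink is of one of two kinds. A \emph{probe node} is labeled with a position $i$
and has one outgoing edge for each possible value of~$x_i$. An \emph{output
node} is labeled with an item of output and has a single outgoing edge. A
program for a decision problem has no output nodes, and its sinks are labeled
with answers. For a node $v$ and an input, the \emph{run from $v$} is the path
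that starts at $v$ and follows the edges selected by the input. The run from the
source is the \emph{computation}. Note that the run from $v$ is defined whether
or not the computation reaches~$v$. The \emph{length} of the program is the
largest number of probes on a path, and the program has \emph{space} $S$ if it
has at most $2^S$ nodes.

We say that a problem \emph{requires length $T$ with space $S$} if there is a
distribution on its inputs under which every program of space $S$ and length
less than $T$ is correct with probability at most $1/2+o(1)$. Such bounds apply
to algorithms in the usual way. Suppose that a randomized algorithm uses
$S\ge\log n$ bits, makes at most $T\le n^2$ probes and errs with probability at
most $1/3$ on every input. By averaging, its random choices can be fixed so that
it errs with probability at most $1/3$ under the given distribution. Its
configurations just before a probe or an output, extended by counters for probes
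and outputs, then form a branching program of length at most $T$ and space
$O(S)$. A bound on the expected time is handled by stopping the algorithm after
ten times that bound.

The hard inputs are obtained by dealing $n$ \emph{cards}, each of which bears a
key, to the $n$ positions in random order. The following lemma limits how well
the cards can be anticipated.

\begin{lemma}
\label{lem:hits}
Let $n$ cards be assigned to $n$ positions by a uniformly random bijection. A
deterministic process inspects distinct positions one by one and learns their
cards. Before each inspection it chooses the position and a \emph{target set} of
at most $L$ cards, depending on the cards seen so far. Call the inspection a
\emph{hit} if the card found belongs to the target set. Then for every integer
$H\ge1$, the probability of at least $H$ hits is at most $(e^2nL/H^2)^H$.
\end{lemma}

\begin{proof}
Given the earlier inspections, the $t$th inspection is a hit with probability at
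most $L/(n-t+1)$. For fixed $1\le t_1<\cdots<t_H\le n$, the inspections with
these numbers are therefore all hits with probability at most
$\prod_{i=1}^HL/(n-t_i+1)\le L^H/H!$. There are at most $n^H/H!$ choices of
$t_1,\ldots,t_H$, and $H!\ge(H/e)^H$.
\end{proof}

Our last auxiliary lemma bounds the growth of the parameters of a hierarchy.

\begin{lemma}
\label{lem:tower}
Let $z_1,\ldots,z_k$ be positive integers with $z_{j+1}\le2^{4z_j}$ for
$j=1,\ldots,k-1$. If $\log^{(k)}\!n\ge8z_1/\gamma$, then $R\ge2^{8z_k}$.
\end{lemma}

\begin{proof}
Let $A=4/\gamma\ge4$. Then $2Az_{j+1}\le2^A\cdot2^{Az_j}\le2^{2Az_j}$. By
induction, $\log^{(k+1-j)}\!n\ge2Az_j$ for $j=1,\ldots,k$. For $j=k$ this says
that $n^\gamma$ is at least the integer $2^{8z_k}$.
\end{proof}

\section{Upper Bounds}

\subsection{Sorting}

In the following theorem, the parameter $k$ governs the trade-off above $n$
bits, and $d$ governs it below $n$ bits.

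\begin{theorem}
\label{thm:upper}
Given an integer $k$ with $1\le k\le\logstar n$ and a power $d$ of $2$ with
$1\le d\le\log n$, the keys can be output in ascending order, together with
their positions, in $O((d+k)n)$ time with $O((n/d)\ceil{\log^{(k)}\!n})$ bits of
working memory. Equal keys appear in the order of their positions. If $d=1$, no
key is probed more than $k$ times.
\end{theorem}

\begin{proof}
Make the keys distinct by treating $x_i$ as the pair $(x_i,i)$. Let $B$ be the
smallest power of~2 with $B\ge\sqrt n$, and divide the input into
$M=\ceil{n/B}$ \emph{blocks} of $B$ consecutive positions. The last block is
filled up with large dummy keys that are neither probed nor output. Each block
will deliver its keys in ascending order, a portion at a time, and the resulting
$M$ sequences will be merged.

Let $\ell_0=n$ and $\ell_i=\ceil{\log\ell_{i-1}}$ for $i=1,\ldots,k$. Then
$\ell_i=\ceil{\log^{(i)}\!n}\ge1$. Put $p_1=1$ and $p_j=2^{j+\ell_{k+2-j}}$ for
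$j=2,\ldots,k$. The $p_j$ are increasing powers of~2, $p_k=O((\log n)^2)$, and
\begin{equation}
\label{eq:p}
p_j\ge2^j\ell_{k+1-j}\quad(2\le j\le k),\qquad
\log p_{j+1}=j+1+\ell_{k+1-j}\quad(1\le j<k).
\end{equation}
For $j=1,\ldots,k$, let
\[
N_j=\frac{B}{dp_j}\ge n^{1/4}\qquad\mbox{and}\qquad w_j=\max\{1,d/2^{j-1}\}.
\]
Cut the sorted sequence of the keys of a block into \emph{stripes of level $j$}
of $N_j$ keys each, and cut its positions into \emph{cells of level $j$} of
$w_j$ positions each. The \emph{sketch} of a stripe of level $j$ is the sorted
list, with repetitions, of the numbers of the cells of level $j$ that contain
its keys. There are $B/w_j=N_jF_j$ such cells, where $F_j=dp_j/w_j$ is a power
of~2 bounded by $2^{j-1}p_j$. By Lemma~\ref{lem:elias}, a sketch fits in
$N_j(2+\log F_j)$ bits.

For every block we remember the number $t$ of keys that it has delivered and the
last of these. For $j=1,\ldots,k-1$ we also keep the sketches of all stripes of
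level $j+1$ within the most recently opened stripe of level~$j$. When the block
is asked for its next portion, we go through $j=1,\ldots,k$ and, whenever $N_j$
divides $t$, \emph{open} the stripe of level $j$ that begins with the $(t+1)$st
key of the block.

To open a stripe of level $j$, probe each position in the cells named in its
sketch once. For $j>1$ the sketch is available because the enclosing stripe of
level $j-1$ is the one opened last at that level. For $j=1$ no sketch is used,
and all $B=N_1w_1$ positions are probed. Discard the keys that are no larger than
the last key delivered, if any, and sort the others. All keys of the stripe are
among them, and all smaller keys of the block have been discarded, so the first
$N_j$ keys form the stripe. If $j<k$, compute the sketches of its substripes,
using one more radix sort, and store them in place of the old ones. If $j=k$,
deliver the stripe as the next portion.

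Opening a stripe of level $j$ takes $O(N_jw_j)$ time, and every stripe is opened
once. Since $\sum_jw_j\le2d+k$, the total over all blocks is $O((d+k)n)$. If
$d=1$, every cell is a single position and every stripe of level~1 is a whole
block, so each key is probed once per level. By~(\ref{eq:p}), the sketches kept
for level $j+1$ of a block occupy at most
\[
N_j(2+j+\log p_{j+1})=\frac{B}{dp_j}\,(2j+3+\ell_{k+1-j})
\]
bits. This is $(B/d)(5+\ell_k)$ for $j=1$ and at most $(B/d)(2j+4)/2^j$ for
$j\ge2$. All sketches together therefore need $O((n/d)\ell_k)$ bits.

For the merging we use forecasting~\cite[Section~5.4.6]{Knu98}. Let the
\emph{front} of a block be the last key that it has delivered, $-\infty$ if
there is none, and $+\infty$ once the block is exhausted. Let $\theta$ be the
smallest front, maintained with a binary heap. Repeatedly ask a block with front
$\theta$ for its next portion and add the portion to a \emph{pool}. After every
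$M$ portions, sort the pool, and output and remove its keys that are at
most~$\theta$. Every undelivered key exceeds $\theta$, and at the end
$\theta=+\infty$, so the output is correct.

The value of $\theta$ never decreases, and when a block is asked for a portion,
all of its earlier keys are at most~$\theta$. A round of output therefore leaves
in the pool only keys from the latest portion of each block. Hence the pool never
holds more than $2MN_k$ keys. It occupies $O((n\log n)/(dp_k))$ bits, which is
$O((n/d)\ell_k)$ both for $k=1$ and, by~(\ref{eq:p}), for $k\ge2$. The pool is
sorted $B/N_k$ times at a total cost of $O(n)$. The heap and the divisibility
tests cost $O(\log n)=O(N_k)$ time per portion. Finally, the heap, the variables
of the blocks and a common scratch area for opening stripes take
$O(\sqrt n\log n)=O(n/d)$ bits.
\end{proof}

\subsection{Inversions and the Memory Game}

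\begin{theorem}
\label{thm:upper-parity}
For $S\ge n$, the parity of the number of inversions can be computed, and the
memory game can be solved, in $O(n\lambda(n,S))$ time with $O(S)$ bits of working
memory.
\end{theorem}

\begin{proof}
Run the algorithm of Theorem~\ref{thm:upper} with $d=1$ and $k=\lambda(n,S)$.
Equal keys appear consecutively, which solves the memory game.

The sequence of positions produced has as many inversions as the input. Process
it in batches of $\ceil{n/\log n}$ positions, keeping the positions of the
earlier batches as a vector of $n$ bits. Before each batch, cut the vector into
pieces of $\ceil{(\log n)/2}$ bits and count, for every piece, the ones to its
right. With a table of $O(\sqrt n)$ entries this takes $O(n/\log n)$ time and
$O(n)$ bits. Afterwards the number of inversions between a given position in the
batch and the earlier batches is found in constant time. The number of
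inversions within the batch has the parity of the permutation that sorts the
batch. We obtain that permutation by radix sorting, and its parity by counting
its cycles. The total additional cost is $O(n)$ time and $O(n)$ bits.
\end{proof}

\section{Lower Bounds}

In this section $S>0$ is the space of the program under consideration and
$s=\ceil{S/n}$, so that the program has at most $2^{sn}$ nodes.

\subsection{Sorting with Sequential Output}

\begin{theorem}
\label{thm:sharp}
For every fixed $\epsilon\in(0,1)$ there is a constant $C$ with the following
property. If $k\ge1$ is an integer, not necessarily constant, and
$\log^{(k)}\!n\ge C\ceil{S/n}$, then every branching program of space $S$ and
length at most $(k+1-\epsilon)n$ sorts a suitably distributed input with
sequential output with probability at most $2^{-\Omega(n)}$.
\end{theorem}

\begin{proof}
Choose a power $q$ of~2 with $q>3/\epsilon$ and let $q_j=2^jq$ for $j\ge0$. Put
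$p_0=1$, $p_1=32q^2$ and, for $j\ge1$,
\[
z_j=sq_jp_j\qquad\mbox{and}\qquad p_{j+1}=2^{3z_j}.
\]
The $p_j$ are increasing powers of~2. We have $z_1=64q^3s$ and
$z_{j+1}\le z_j2^{3z_j}\le2^{4z_j}$. With $C=512q^3/\gamma$,
Lemma~\ref{lem:tower} shows that $n\ge R\ge2^{8z_k}\ge p_k$.

The cards are $0,\ldots,n-1$. Card $r$ bears the key $rR+y_r$, where
$y_0,\ldots,y_{n-1}$ are independent and uniform in $\{0,\ldots,R-1\}$. The cards
are dealt to the positions by an independent and uniformly random
bijection~$\sigma$. Thus the key of card $r$ has rank~$r$.

For $j=0,\ldots,k$, a \emph{stripe of level $j$} consists of the cards $r$ with
a common value of $\floor{rp_j/n}$. There are $p_j$ stripes of level $j$, each
with at most $2n/p_j$ cards, and every stripe of level $j+1$ lies within a stripe
of level~$j$. The \emph{epoch} of a stripe $I$ consists of those probes and
outputs of the computation for which the number of earlier outputs belongs
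to~$I$. Write $E_j(r)$ for the epoch of the stripe of level $j$ that contains
card~$r$, so that $E_0(r)\supseteq\cdots\supseteq E_k(r)$.

Call card $r$ \emph{missed} if it is not probed in $E_k(r)$. For $0\le j<k$,
call it \emph{late at level $j$} if it is probed in $E_j(r)$ and the first such
probe belongs to $E_{j+1}(r)$. A card that is not missed is probed in $E_k(r)$
and also in $E_j(r)\setminus E_{j+1}(r)$ for every level $j$ at which it is not
late. These sets are disjoint. If $\mu$ cards are missed and $\nu_j$ cards are
late at level $j$, the number of probes is therefore at least
\begin{equation}
\label{eq:count}
(k+1)(n-\mu)-\sum_{j=0}^{k-1}\nu_j.
\end{equation}

We first bound the number of late cards. Fix $y_0,\ldots,y_{n-1}$, a level
$j<k$, a stripe $I$ of level $j$ with first card $a$, and a node~$v$. Consider
the process that follows the run from $v$ and inspects a position when this run
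probes it for the first time. If the run has made $t$ outputs by then, the
target set is the stripe of level $j+1$ that contains card $a+t$ (or empty, if
$a+t\ge n$). Should the epoch of $I$ begin at $v$, every card of $I$ that is late
at level $j$ causes a hit. By Lemma~\ref{lem:hits} with $L=2n/p_{j+1}$ and
$H=\ceil{n/(q_jp_j)}$, the probability of at least $H$ hits is at most
\[
\bigl(15q_j^2p_j^2/p_{j+1}\bigr)^H.
\]
For $j=0$ this is at most $2^{-n/q}$, and the epoch of the only stripe begins at
the source. For $j\ge1$ we have $15q_j^2p_j^2\le15z_j^2\le2^{z_j}$ and
$z_jH\ge sn$, so the probability is at most $2^{-2z_jH}\le2^{-2sn}$. Summing over
all nodes $v$, we find that $I$ contains $H$ or more cards that are late at level
$j$ with probability at most $2^{-n}$.

Next we bound the number of missed cards. Fix $\sigma$, a stripe $I$ of level
$k$ and a node $v$, and let $H=\ceil{n/(q_kp_k)}$. Follow the run from $v$ until
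it has made $|I|$ outputs or ends. Given the keys probed on this path, its
outputs are determined, while the values $y_r$ of the cards that it does not
probe remain independent and uniform. The probability that the path outputs the
keys of $I$ although it fails to probe at least $H$ of them is thus at most
$R^{-H}\le2^{-8z_kH}\le2^{-2sn}$. Summing over $v$ again, we see that with
probability at most $2^{-n}$ the computation is correct and misses $H$ or more
cards of~$I$.

The levels $1,\ldots,k$ have at most $2n$ stripes altogether. Except with
probability $2^{-n/q}+2n2^{-n}$, a computation is therefore incorrect or
satisfies $\mu\le n/q_k$ and $\nu_j\le n/q_j$ for all $j<k$. In the latter case,
since $k+1\le2^k$, the quantity~(\ref{eq:count}) is at least
$(k+1-3/q)n>(k+1-\epsilon)n$, which exceeds the length of the program.
\end{proof}

\begin{corollary}
\label{cor:stairs}
The following holds for sorting with sequential output, both for deterministic
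algorithms and for randomized algorithms with error probability at most $1/3$.
\begin{itemize}
\item[(a)] For fixed $k\ge1$ and $\epsilon\in(0,1)$ and every $T$ with
$kn\le T\le(k+1-\epsilon)n$, the number of bits necessary and sufficient to sort
with at most $T$ probes is $\Theta(n\log^{(k)}\!n)$.
\item[(b)] For $S\ge n$, the number of probes necessary and sufficient to sort
with $O(S)$ bits is $(\lambda(n,S)\pm O(1))n$.
\end{itemize}
\end{corollary}

\begin{proof}
The upper bounds are those of Theorem~\ref{thm:upper} for $d=1$. The lower bound
in~(a) is immediate from Theorem~\ref{thm:sharp}. For~(b), apply that theorem
with $\epsilon=1/2$ and use Lemma~\ref{lem:lambda}, according to which its
hypothesis holds for all $k\le\lambda(n,S)-O(1)$.
\end{proof}

\subsection{Inversions and the Memory Game}
\label{subsec:parity}

The previous proof used the output as a clock. A program for a decision problem
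has no such clock, so we build the hierarchy on the sequence of probes instead.
The hard input consists of pairs of keys that are adjacent in the sorted order
but stored at unrelated positions. We first show that a short program cannot
arrange to probe the two keys of most pairs at nearly the same time. It then has
to compare them through its memory, which turns out to be too small for the
purpose.

Assume that $n=2m$ is even; otherwise give the last key the value $u-1$ and
ignore it. The cards are $(g,\alpha)$ for $g\in\{0,\ldots,m-1\}$ and
$\alpha\in\{0,1\}$. The cards $(g,0)$ and $(g,1)$ are \emph{partners} and form
\emph{pair}~$g$. As before, the cards are dealt by a uniformly random
bijection~$\sigma$.

Consider a program of space $S$ and length at most $kn$, where $k\ge1$ is an
integer with
\begin{equation}
\label{eq:short}
\lambda(n,S)\ge9k+C_0,\qquad C_0=13+\ceil{\log(1/\gamma)}.
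\end{equation}
Let $K=8k$ and $p_0=1$ and, for $j\ge0$, let $z_j=8Ksp_j$ and
$p_{j+1}=2^{3z_j}$. Then $z_0=64ks$ and $z_{j+1}\le2^{4z_j}$.
Lemma~\ref{lem:lambda}(a), used with $t=k+C_0-4$, gives
$\log^{(K+3)}\!n\ge512ks/\gamma=8z_0/\gamma$. Lemma~\ref{lem:tower}, applied to
$z_0,\ldots,z_{K+2}$, then gives
$\log R\ge8z_{K+2}\ge3p_{K+2}\ge3\cdot2^{p_{K+1}}$. Write $D=p_K$. Since
$z_K\ge64sD$, we have $p_{K+1}\ge z_K2^{z_K}\ge12sD2^D$, and hence
\begin{equation}
\label{eq:rho}
3/\log R\le2^{-12sD2^D}.
\end{equation}
In particular, $R\ge64$ and $D\le\log\log n$.

Number the probes of a computation from~0. For $j=0,\ldots,K$, a \emph{window of
level $j$} consists of the numbers $t\in\{0,\ldots,kn-1\}$ with a common value of
$\floor{tp_j/(kn)}$. There are $p_j$ windows of level $j$, each of size at most
$2kn/p_j$, and the windows of different levels are nested. We say that a pair
\emph{meets} if both of its cards are probed in one window of level~$K$.

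\begin{lemma}
\label{lem:meet}
Assume~(\ref{eq:short}) and let the cards bear arbitrary fixed keys. With
probability at least $1-n2^{-n}$, at most $m/2$ pairs meet.
\end{lemma}

\begin{proof}
Call a pair \emph{lucky} in a window $W$ of level $j<K$ if both of its cards are
probed in $W$ and their first probes in $W$ belong to the same window of level
$j+1$. Suppose that a pair meets in the window $W_K$, and let
$W_0\supseteq\cdots\supseteq W_K$ be the windows that contain it. If the pair is
not lucky in $W_j$, one of its cards is probed in $W_j\setminus W_{j+1}$. A pair
that meets and is nowhere lucky therefore receives at least $K$ probes, and there
are at most $kn/K=m/4$ such pairs.

To count the lucky pairs, fix a window $W$ of level $j<K$ and a node~$v$. Follow
the run from $v$, giving its probes the numbers in $W$, until these are used up
or the run ends. Inspect a position when this run probes it for the first time.
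The target set consists of the partners of all cards probed so far in the current
window of level $j+1$. If the computation makes the first probe of $W$ at $v$,
every pair that is lucky in $W$ causes a hit, namely at the later of its two
first probes. Apply Lemma~\ref{lem:hits} with $L=2kn/p_{j+1}$ and
$H=\ceil{n/(8Kp_j)}$. Because $z_j\ge64k$,
\[
\frac{e^2nL}{H^2}\le\frac{15k(8Kp_j)^2}{p_{j+1}}
\le\frac{z_j^3}{2^{3z_j}}\le2^{-2z_j}.
\]
Moreover $z_jH\ge sn$, so the probability of at least $H$ hits is at most
$2^{-2sn}$. Sum this over the at most $2^{sn}$ nodes and the at most $n$ windows.
Except with probability $n2^{-n}$, every window of every level $j<K$ has fewer
than $n/(8Kp_j)$ lucky pairs. In that case at most $n/8=m/4$ pairs are lucky
anywhere.
\end{proof}

\begin{corollary}
\label{cor:memory}
The memory game requires length $\Omega(n\lambda(n,S))$ with space~$S$.
\end{corollary}

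\begin{proof}
Give both cards of pair $g$ the key~$g$. Modify a program of length $T$ so that
it stops after $m$ outputs and follows each output with probes of the two
positions named in it. The length becomes at most $T+n$ and the space
$S+O(\log n)$. In a correct computation, a pair fails to meet only if its two
added probes straddle the border between two windows of level $K$, which happens
to fewer than $D<m/2$ pairs. By Lemmas \ref{lem:meet} and~\ref{lem:lambda}(b), a
program that succeeds with constant probability has
$T\ge(\lambda(n,S)/9-O(1))n$. We also have $T\ge m-1$, since a shorter program
leaves two pairs unprobed and matches their four cards correctly with probability
at most $1/3$.
\end{proof}

For the decision problem we need pairs of integers that are hard to compare. Let
$\mathcal D$ be the distribution on the pairs $(a,b)\in\{0,\ldots,R-1\}^2$ with
$a\ne b$ that gives $(a,b)$ the probability $1/(Z|b-a|)$, where
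\[
Z=2\sum_{t=1}^{R-1}\frac{R-t}{t}\ge2R(\ln R-1).
\]
The next lemma is not new. Srinivasan and Yehudayoff~\cite{SriY23} used
essentially this distribution to bound the discrepancy of a single comparison,
and the extension to several comparisons through tensor powers is
standard~\cite{Sha03}. We include the short proof.

\begin{lemma}
\label{lem:disc}
Let $R\ge64$, draw $(a_1,b_1),\ldots,(a_h,b_h)$ independently from $\mathcal D$,
and let $f$ and $f'$ be functions from $\{0,\ldots,R-1\}^h$ to $\{0,1\}$. Then
\[
\Bigl|\mathbb E\Bigl[f(a_1,\ldots,a_h)\,f'(b_1,\ldots,b_h)
\prod_{i=1}^h\sgn(b_i-a_i)\Bigr]\Bigr|\le(3/\log R)^h.
\]
\end{lemma}

\begin{proof}
Let $Q$ be the $R\times R$ matrix with $Q_{ab}=1/(b-a)$ for $a\ne b$ and zeros on
the diagonal. For all $a$ and $b$,
$Q_{ab}=2\pi\mathrm i\int_0^1(t-\frac12)e^{2\pi\mathrm i(b-a)t}\,dt$. The
Cauchy--Schwarz inequality and Parseval's identity therefore show that $Q$ has
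spectral norm at most $\pi$ (this is Hilbert's inequality). The expectation in
question equals $Z^{-h}f^{\mathsf T}Q^{\otimes h}f'$, and $f$ and $f'$, viewed as
vectors, have Euclidean length at most $R^{h/2}$. Its absolute value is thus at
most $(\pi R/Z)^h$. Finally, $\pi/(2(\ln R-1))\le3/\log R$ for $R\ge64$.
\end{proof}

\begin{theorem}
\label{thm:parity}
Each of the following problems requires length $\Omega(n\lambda(n,S))$ with
space~$S$:
\begin{itemize}
\item[(a)] Deciding whether the number of inversions is even;
\item[(b)] Sorting with indexed output.
\end{itemize}
\end{theorem}

\begin{proof}
For $g=0,\ldots,m-1$, draw $(y_{g,0},y_{g,1})$ from $\mathcal D$, independently
of each other and of~$\sigma$. Give card $(g,\alpha)$ the key
$2Rg+2y_{g,\alpha}+\alpha<nR$. The keys of pair $g$ have the ranks $2g$ and
$2g+1$, and $(g,0)$ has the smaller key exactly if $y_{g,0}<y_{g,1}$. Let
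\[
\chi=\prod_{g=0}^{m-1}\sgn(y_{g,1}-y_{g,0}).
\]
Consider a program that gives an answer $\psi\in\{-1,1\}$, and let $\eta$ be any
function from bijections to $\{-1,1\}$. We claim that
\begin{equation}
\label{eq:corr}
|\mathbb E[\psi\,\eta(\sigma)\chi]|\le(n+1)2^{-n}
\end{equation}
if the length of the program is less than $m$, and also if it is at most $kn$ for
an integer $k\ge1$ that satisfies~(\ref{eq:short}).

In the first case every computation leaves some pair unprobed. Exchanging
$y_{g,0}$ and $y_{g,1}$ for the first such pair $g$ preserves the computation and
the probability of the input and changes the sign of~$\chi$. Hence the
expectation is~0.

In the second case, let the \emph{trace} of a computation be the sequence
$(A_1,v_1,\ldots,A_D,v_D)$. Here $A_i$ is the set of positions probed in the
$i$th window of level $K$, and $v_i$ is the node reached at the end of that
window. If the computation has ended by then, $v_i$ is its sink. Let $v_0$ be the
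source. There are at most $(2^n2^S)^D\le2^{2sDn}$ traces, and the trace
determines~$\psi$. An input has a given trace exactly if it satisfies the
following condition $X_i$ for $i=1,\ldots,D$: The run from $v_{i-1}$, followed
for as many probes as the $i$th window has elements or until it ends, probes
precisely the positions in $A_i$ and arrives at~$v_i$. Whether $X_i$ holds
depends only on the keys at the positions in~$A_i$.

Fix~$\sigma$. The trace now determines which pairs meet. Call it \emph{good} if
at most $m/2$ pairs meet, and consider one good trace~$\tau$. For every pair $g$
that does not meet, let $J_g$ be the set of those $i$ for which $A_i$ contains
the position of card $(g,0)$. By the pigeonhole principle there are a set
$J\subseteq\{1,\ldots,D\}$ and a set $G$ of $h\ge(m/2)/2^D=n/2^{D+2}$ pairs that
do not meet and satisfy $J_g=J$ for all $g\in G$. For $g\in G$, no window outside
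of $J$ probes $(g,0)$ and, since $g$ does not meet, no window in $J$ probes
$(g,1)$.

Fix the keys of all pairs outside of~$G$ as well. The conjunction of the $X_i$
with $i\in J$ is then a function $f$ of $(y_{g,0})_{g\in G}$, and the conjunction
of the other $X_i$ is a function $f'$ of $(y_{g,1})_{g\in G}$. The indicator
$\mathbf 1_\tau$ of the event that the trace is $\tau$ equals their product. On
this event, $\psi\,\eta(\sigma)\chi$ is a fixed sign times
$\prod_{g\in G}\sgn(y_{g,1}-y_{g,0})$. Apply Lemma~\ref{lem:disc}, average over
the keys outside of $G$ and use~(\ref{eq:rho}) to obtain
\[
\bigl|\mathbb E[\mathbf 1_\tau\,\psi\,\eta(\sigma)\chi\mid\sigma]\bigr|
\le(3/\log R)^h\le2^{-3sDn}.
\]
For every $\sigma$, the good traces together thus contribute at most
$2^{2sDn}\cdot2^{-3sDn}\le2^{-n}$ in absolute value. By Lemma~\ref{lem:meet},
averaged over the keys of the cards, the trace fails to be good with probability
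at most $n2^{-n}$. This proves~(\ref{eq:corr}). Consequently, computing
$\eta(\sigma)\chi$ requires length
$\max\{m,\floor{(\lambda(n,S)-C_0)/9}n\}=\Omega(n\lambda(n,S))$.

For part~(a), identify card $(g,\alpha)$ with the number $2g+\alpha$ and let
$\eta(\sigma)$ be the sign of the permutation~$\sigma$. Each pair with
$y_{g,0}>y_{g,1}$ contributes one transposition to the sorted order, so the
number of inversions is even exactly if $\eta(\sigma)\chi=1$.

For part~(b), take $\eta=1$. The key of rank $2g$ is odd exactly if
$y_{g,0}>y_{g,1}$. A sorting program can therefore be made to compute $\chi$ by
counting, modulo~2, its outputs that have an even rank and an odd key. This
leaves the length unchanged and adds 1 to the space, which is harmless by
Lemma~\ref{lem:lambda}(b).
\end{proof}

\subsection{The Complete Trade-Off}

It remains to supply the term $n^2/S$. For sequential output this is Beame's
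theorem. For indexed output we use the method of Borodin and Cook with an input
distribution under which each output in a fixed half of the output is uncertain
by a constant number of bits.

\begin{lemma}
\label{lem:quadratic}
For $S\le n/20$, sorting with indexed output requires length $\Omega(n^2/S)$ with
space~$S$.
\end{lemma}

\begin{proof}
We may assume that $S\ge\log n$, since a smaller program cannot make $n$ outputs.
Let $m=\floor{n/2}$, let $x_i=2i$ for $i=1,\ldots,m$, and draw the other keys
independently and uniformly from $\{1,3,\ldots,2m-1\}$. The rank of the key $2i$
is $i-1$ plus the number of odd keys smaller than~$2i$. Put $m'=\floor{m/2}$ and
$H=\ceil{4S}$. Call a node $v$ \emph{productive} for an input if the run from $v$
makes at least $H$ outputs with even keys before its $(m'+1)$st probe, and the
first $H$ of these are correct and have distinct keys.

Fix $v$ and condition on this initial part of the run. Some number $\nu\ge m/2$
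of the odd keys have not been probed, and they are still independent and uniform.
Let $2i_1<\cdots<2i_H$ be the keys in the $H$ outputs and put $i_0=0$. The
outputs can be correct only if, for $t=1,\ldots,H$, the number of unprobed keys
strictly between $2i_{t-1}$ and $2i_t$ has a prescribed value.

Suppose for a moment that the number of unprobed odd keys is a Poisson variable
with mean~$\nu$. The $H$ numbers are then independent Poisson variables with
means of at least $\nu/m\ge1/2$. Each is the sum of a Poisson variable with mean
$1/2$ and an independent variable, and so takes any given value with probability
at most $e^{-1/2}$. A Poisson variable with mean $\nu$ equals $\nu$ with
probability at least $1/(e\sqrt\nu)$. Conditioning on this event, we conclude
that $v$ is productive with probability at most $e\sqrt n\,e^{-H/2}$. The
probability that any node is productive is therefore at most
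$e\sqrt n\,2^Se^{-2S}=o(1)$.

A correct computation with at most $T$ probes splits into at most $T/m'+1$ pieces
with at most $m'$ probes each, and it outputs $m$ even keys. If no node is
productive, each piece outputs fewer than $H$ of them. Hence
$T\ge m'(m/H-1)=\Omega(n^2/S)$.
\end{proof}

\begin{theorem}
\label{thm:main}
Let $c>1$ be fixed and let $S\ge\log n$. A deterministic word-RAM algorithm sorts
$n$ integers from $\{0,\ldots,\floor{n^c}-1\}$, given in read-only memory, with
sequential output in
\[
O\bigl(n^2/S+n\,\lambda(n,S)\bigr)
\]
time with $O(S)$ bits of working memory. Every algorithm for this problem that
uses $O(S)$ bits makes $\Omega(n^2/S+n\lambda(n,S))$ probes on some input, in
expectation, even if it is randomized, errs with probability up to $1/3$ and uses
indexed output.
\end{theorem}

\begin{proof}
For $S\ge n$, use Theorem~\ref{thm:upper} with $d=1$ and $k=\lambda(n,S)$. For
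$n/\log n\le S<n$, use it with $k=\logstar n=\lambda(n,S)$ and with $d$ the
largest power of~2 bounded by $n/S$. For $S<n/\log n$, use the algorithm of
Pagter and Rauhe~\cite{PagR98} quoted in Section~\ref{sec:intro}.

For the lower bound, convert the algorithm to a branching program of space
$S'=O(S)$ as in Section~\ref{sec:prelim}. Sequential output becomes indexed
output if a counter is added. Theorem~\ref{thm:parity}(b) and
Lemma~\ref{lem:lambda}(b) give the bound $\Omega(n\lambda(n,S))$. If
$S'\le n/20$, Lemma~\ref{lem:quadratic} gives the bound $\Omega(n^2/S)$, and
otherwise $n^2/S=O(n)$ is covered by the first bound.
\end{proof}

\end{document}
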